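\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb R}
\def\d{\,\mathrm d}
\def\e{\mathrm e}
\def\M{\mathrm M}
\def\N{\mathcal N}
\def\g{\mathsf g}
\def\y{\mathsf y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Noncommutative bilinear Hilbert transforms]{Sparse bounds for bilinear Hilbert transforms\\ on noncommutative $L^p$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove sparse bounds for the bilinear Hilbert transform, and for all bilinear multipliers singular along a nondegenerate line, on functions valued in a H\"older triple of noncommutative spaces $L^{r_1},L^{r_2},L^{r_3}$ with $2<r_j<\infty$. Weighted and quasi-Banach estimates follow, as does a bilinear analogue of Macaev's theorem on triangular truncation. For this class of multipliers the range of triples is sharp up to its boundary: one fixed multiplier is unbounded on the Schatten classes whenever some $r_j<2$.
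\end{abstract}
\maketitle

\section{Main results}

Let $\N$ be a von Neumann algebra with a faithful normal finite trace $\tau$. We write $\|A\|_r=\tau(|A|^r)^{1/r}$ for the norm of $L^r(\N)$ and $\|A\|_\infty$ for the operator norm. The main example is a matrix algebra with its usual trace, where $L^r(\N)$ is the Schatten class $S^r$. No constant below depends on $(\N,\tau)$, so semifinite algebras are covered by compressing to projections of finite trace.

Let $\Gamma=\{\xi\in\R^3:\xi_1+\xi_2+\xi_3=0\}$ and fix $\gamma\in\Gamma$ with nonzero coordinates. Denote by $\mathcal M$ the class of smooth functions $m$ on $\Gamma\setminus\R\gamma$ such that
\[
|\partial^\alpha m(\xi)|\lesssim_\alpha \operatorname{dist}(\xi,\R\gamma)^{-|\alpha|}\qquad\text{for all }\alpha .
\]
We study the operators and forms
\begin{align*}
T_m(f_1,f_2)(x)&=\frac1{4\pi^2}\int_\Gamma m(\xi)\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\e^{ix(\xi_1+\xi_2)}\d\xi_1\d\xi_2,\\
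\Lambda_m(f_1,f_2,f_3)&=\int_\R\tau\big(T_m(f_1,f_2)f_3\big)\d x .
\end{align*}
The bilinear Hilbert transform is the case $\gamma=(1,1,-2)$, $m=\operatorname{sign}(\xi_1-\xi_2)$. For scalar functions $T_m$ maps $L^3\times L^3$ to $L^{3/2}$ \cite{LT,MTT}. Thus both expressions make sense on $L^3\otimes\N$, the space of finite sums $\sum h_kA_k$ with $h_k\in L^3(\R)$ and $A_k\in\N$.

For scalar functions $h_j$ and intervals $I$, put
\[
\langle h\rangle_{p,I}=\Big(\frac1{|I|}\int_I|h|^p\Big)^{1/p},\qquad
\M_{\vec p}(h_1,h_2,h_3)=\sup_I\mathbf 1_I\prod_{j=1}^3\langle h_j\rangle_{p_j,I}.
\]
A collection $\mathcal S$ of intervals is \emph{sparse} if its members contain pairwise disjoint sets of more than half their length. We use the equivalence \cite[Section 1]{CDO2}
\[
\int_\R\M_{\vec p}(h_1,h_2,h_3)\d x\sim\sup_{\mathcal S\text{ sparse}}\sum_{I\in\mathcal S}|I|\prod_{j=1}^3\langle h_j\rangle_{p_j,I}
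\]
to state sparse bounds in terms of $\M_{\vec p}$. Culiuc, Di Plinio and Ou \cite{CDO1} proved that the scalar forms $\Lambda_m$ obey sparse bounds when
\begin{equation}\label{scalar}
1<p_1,p_2,p_3<\infty,\qquad \sum_{j=1}^3\frac1{\min\{p_j,2\}}<2 .
\end{equation}
In \cite{CDO2} they showed that any scalar sparse bound extends to H\"older triples of spaces $\ell^{r_j}$ with $r_j>p_j$. For $\Lambda_m$ this reaches every H\"older triple in $(1,\infty)^3$; see also \cite{BM}. Lorist and Nieraeth \cite{LN} extended the principle to Banach function spaces. Laukkarinen and Lorist \cite{LL} obtained a convex body version, with constants that depend on the dimension.

Outside the class of lattices, the bilinear Hilbert transform and its models were studied in \cite{HLP,DO,AU,DLMV2}. The results of \cite{AU,DLMV2} concern spaces $X_j=[Y_j,H_j]_{2/\rho_j}$, with $Y_j$ UMD and $H_j$ Hilbert, and require $\sum1/\rho_j>1$. For $X_j=S^{r_j}$ one has $\rho_j\ge\max\{r_j,r_j'\}$, so this condition excludes every H\"older triple of Schatten classes. By contrast, multilinear Calder\'on--Zygmund operators are known to extend to such triples \cite{DLMV1}. Our two theorems determine, up to the boundary, the triples to which the class $\mathcal M$ extends.

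\begin{theorem}\label{main}
Let $2<r_1,r_2,r_3<\infty$ with $\sum1/r_j=1$, and let $r_j'<p_j<\infty$. For $m\in\mathcal M$ and $f_j\in L^3\otimes\N$,
\begin{equation}\label{mainineq}
|\Lambda_m(f_1,f_2,f_3)|\lesssim\int_\R\M_{\vec p}\big(\|f_1\|_{r_1},\|f_2\|_{r_2},\|f_3\|_{r_3}\big)\d x .
\end{equation}
The constant depends only on $\vec r,\vec p,\gamma$ and finitely many of the symbol bounds of $m$.
\end{theorem}

Here and below $\|f\|_r$ denotes the scalar function $x\mapsto\|f(x)\|_r$. Since $\sum1/r_j'=2$, the exponents $\vec p$ come arbitrarily close to the boundary of \eqref{scalar}. For $\N=\mathbb C$, varying $\vec r$ recovers all of \eqref{scalar}.

\begin{theorem}\label{sharp}
There exists $m\in\mathcal M$ with the following property. Let $r_j\in[1,\infty]$ with $\sum1/r_j=1$, and let $q_1,q_2,q\in(0,\infty]$. Suppose that
\begin{equation}\label{hyp}
\|T_m(f_1,f_2)\|_{L^q(\R;S^{r_3'})}\lesssim\|f_1\|_{L^{q_1}(\R;S^{r_1})}\|f_2\|_{L^{q_2}(\R;S^{r_2})}
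\end{equation}
for matrix-valued Schwartz functions, uniformly in the size of the matrices. Then
\[
\min\{r_1,r_2,r_3\}\ge2\qquad\text{and}\qquad\frac1q\ge\frac12-\frac1{\max\{r_1,r_2\}} .
\]
\end{theorem}

In particular the extension principle of \cite{CDO2} fails, already for the class $\mathcal M$, when $\ell^r$ is replaced by $S^r$. Norm inequalities following from Theorem \ref{main} are given in Section \ref{S4}.

\begin{remark}
Theorem \ref{main} rests on a noncommutative form of the size and energy estimate of Muscalu, Tao and Thiele \cite{MTT}, Lemma \ref{SE} below. We prove it by a heat flow, without selecting trees. We credit to the work \cite{OAI} on the scalar triangular Hilbert transform the idea of evolving Gaussian weights inside a trace functional of two adjacent kernels, and of absorbing a mixed derivative with a one-kernel functional. Its ancestors are the telescoping arguments of \cite{Kov,Dur}. One should expect that method to give the noncommutative estimate for the symbol $\operatorname{sign}(\xi_1-\xi_2)$ when all exponents of the form equal $3$. Here we need unequal exponents, symbols that vary along the singular line, and localization to stopping regions.
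\end{remark}

\begin{remark}
We do not decide the boundary case $\min r_j=2$, nor the exact set of admissible $\vec p$ for given $\vec r$. Theorem \ref{sharp} concerns the class $\mathcal M$, as does the sharpness of \eqref{scalar} in \cite{CDO1}. The particular symbol $\operatorname{sign}(\xi_1-\xi_2)$ may admit more triples.
\end{remark}

\subsection{Proof of Theorem \ref{sharp}}
The vector $\beta=(1,0,-1)\in\Gamma$ is not in $\R\gamma$. Let $c>0$ be small, and let $\Psi\in C_c^\infty(\Gamma)$ equal $1$ for $|\xi|\le c$ and vanish for $|\xi|\ge2c$. Put $\lambda_k=3\cdot2^k/c$. For each $n$ choose an arithmetic progression $\eta_1,\dots,\eta_n$ with a very large step, and define
\[
m_n(\xi)=\sum_{k,l=1}^nF_{kl}\,\Psi\Big(\frac{\xi-\lambda_k\beta-\eta_l\gamma}{\lambda_k}\Big),\qquad F_{kl}=\e^{2\pi ikl/n}.
\]
The summands have disjoint supports, lying at distance $\sim\lambda_k$ from $\R\gamma$. Define $\widetilde m_n$ in the same way with $\beta=(0,1,-1)$. If all the progressions are placed far apart, then $m=\sum_n(m_n+\widetilde m_n)$ belongs to $\mathcal M$.

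Take a nonzero Schwartz function $\phi$ with $\widehat\phi\ge0$ supported in $[-1,1]$, so that $|\phi|\gtrsim1$ on $[0,1]$. For $n\times n$ matrices $A,B$ let
\[
f_1=\phi\,\diag(\e^{i\lambda_kx})\,A\,\diag(\e^{i\gamma_1\eta_lx}),\qquad f_2=\phi\,\diag(\e^{i\gamma_2\eta_lx})\,B .
\]
The symbol $m$ equals $F_{kl}$ on the frequencies that pair the $(k,l)$ entry of $f_1$ with the $l$th row of $f_2$. Hence, with $\circ$ the entrywise product,
\[
T_m(f_1,f_2)=\phi^2\diag(\e^{i\lambda_kx})\,(F\circ A)\,\diag(\e^{-i\gamma_3\eta_lx})\,B .
\]
Let $J$ be the matrix with all entries $1$. Then $\|J\|_r=n$ and $\|F\|_r=n^{1/2+1/r}$. We test \eqref{hyp} on three pairs.
\begin{itemize}
\item $(A,B)=(\overline F,\mathrm{Id})$ gives $n\lesssim n^{1/2+1/r_1+1/r_2}$, so $r_3\ge2$.
\item $(A,B)=(J,\mathrm{Id})$ gives $n^{1/2+1/r_1+1/r_2}\lesssim n^{1+1/r_2}$, so $r_1\ge2$.
\item $(A,B)=(\overline F,J)$ gives an output of norm $n|\phi|^2|\sum_l\e^{-i\gamma_3\eta_lx}|$. This is $\gtrsim n^2$ on a set of measure $\gtrsim1/n$. Thus $n^{2-1/q}\lesssim n^{3/2+1/r_1}$, so $1/q\ge1/2-1/r_1$.
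\end{itemize}
Transposing the matrices and using $\widetilde m_n$ exchanges the indices $1$ and $2$, and gives the remaining conditions. \qed

\section{Proof of Theorem \ref{main}}

We may assume $p_j\le2$, since the right side of \eqref{mainineq} increases with $p_j$. Both sides are then continuous under $L^3$ approximation of the scalar coefficients of $f_j$. So we may assume that the $f_j$ are \emph{step functions}, that is, finite sums $\sum\mathbf 1_{I_k}A_k$ over bounded intervals.

Write $\omega(y)=(1+|y|)^{-1}$, $D=-i\,\mathrm d/\mathrm dy$, and $w_t=t^{-1}w(\cdot/t)$ for dilates. Points of the upper half-plane are $z=(x,t)$, with measure $\mathrm dz=\mathrm dx\,\mathrm dt/t$. For $h\ge0$ define the tailed average
\[
[h](z)=(\omega^8)_t*h(x).
\]

\subsection{The model form}
Let $\varphi_1,\varphi_2,\varphi_3$ be smooth functions supported in fixed, pairwise disjoint compact subsets of $\R$. Define
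\[
f_j^z(y)=f_j\Big(x+\frac{ty}{\gamma_j}\Big),\qquad f_j^{z,\zeta}=\varphi_j(D-\zeta)f_j^z,
\]
\[
\mathsf a(z)=\int_\R\big|\tau\big(f_1^{z,\zeta}(0)f_2^{z,\zeta}(0)f_3^{z,\zeta}(0)\big)\big|\d\zeta .
\]
We shall prove that
\begin{equation}\label{model}
\int\mathsf a\d z\lesssim\int_\R\M_{\vec p}\big(\|f_1\|_{r_1},\|f_2\|_{r_2},\|f_3\|_{r_3}\big)\d x,
\end{equation}
uniformly over $\varphi_j$ with $\|\varphi_j\|_{C^\theta}\le1$, for an integer $\theta=\theta(\vec r)$.

This implies \eqref{mainineq} by the usual Whitney decomposition, which we recall. Fix $\beta\in\Gamma\setminus\R\gamma$. By splitting $m$ and changing the sign of $\beta$, we may assume that $m$ is supported on the side of $\R\gamma$ containing $\beta$. The numbers $\beta_j/\gamma_j$ are pairwise distinct, because if two agree then all three do. Choose $\psi_j\in C_c^\infty(\R)$ with disjoint supports and $\psi_j=1$ near $\beta_j/\gamma_j$. Choose $\Psi\in C_c^\infty(\Gamma)$, supported close to $\beta$, such that $\iint\Psi(t\xi-\zeta\gamma)\d\zeta\d t/t=1$ on that side of the line.

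The functions $\eta\mapsto m((\eta+\zeta\gamma)/t)\Psi(\eta)$ form a bounded set in $C_c^\infty(\Gamma)$. Fourier inversion in $(\eta_1/\gamma_1,\eta_2/\gamma_2)$ therefore gives
\[
m(\xi)=\int_{\R^2}\iint c_{\zeta,t}(v)\prod_{j=1}^3\varphi_j^v\Big(\frac{t\xi_j}{\gamma_j}-\zeta\Big)\d\zeta\,\frac{\mathrm dt}t\d v,\qquad\varphi_j^v(s)=\e^{iv_js}\psi_j(s).
\]
Here $v_3=0$, and $c_{\zeta,t}$ decays rapidly, uniformly in $\zeta,t$. The integral converges absolutely with a bound independent of $\xi$, and $\|\widehat{f_j}\|_\infty\in L^{3/2}(\R)$. We may thus insert it in $\Lambda_m$ and use Fubini's theorem. As $\|\varphi^v_j\|_{C^\theta}$ grows polynomially in $v$, \eqref{model} implies \eqref{mainineq}.

\subsection{Main argument}
Consider a finite family of dyadic subintervals of $I$ that contains $I$, and contains the parent of each of its other members. The union $\Omega$ of the boxes $J\times(|J|/2,|J|]$ over this family is a \emph{stopping region with top $I$}.

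\begin{lemma}\label{local}
For every stopping region $\Omega$ with top $I$,
\[
\int_\Omega\mathsf a\d z\lesssim|I|\prod_{j=1}^3\sup_\Omega\big[\|f_j\|_{r_j}^{p_j}\big]^{1/p_j}.
\]
\end{lemma}

We first deduce \eqref{model}. Put $h_j=\|f_j\|_{r_j}$ and $\mathsf m_j(I)=[h_j^{p_j}](c_I,|I|)$, where $c_I$ is the center of $I$. It suffices to estimate the integral of $\mathsf a$ over the boxes of the dyadic $J\subset I_0$ with $|J|\ge\epsilon$, uniformly in $I_0$ and $\epsilon>0$.

Start from $I_0$. Given a selected interval $I$, select the maximal $J\subset I$ with $|J|\ge\epsilon$ and $\mathsf m_j(J)>C\mathsf m_j(I)$ for some $j$. With $\M$ the Hardy--Littlewood maximal operator,
\[
\mathsf m_j(J)\lesssim\inf_J\M(h_j^{p_j}\mathbf 1_{3I})+\mathsf m_j(I).
\]
For large $C$ these $J$ therefore have total length at most $|I|/4$. The selected intervals form a sparse collection $\mathcal S$. They divide the boxes into stopping regions $\Omega_I$, on which $[h_j^{p_j}]\lesssim\mathsf m_j(I)$. By Lemma \ref{local}, the integral is $\lesssim\sum_{I\in\mathcal S}|I|\prod_j\mathsf m_j(I)^{1/p_j}$.

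Since $p_j\le2$, we have $\mathsf m_j(I)^{1/p_j}\lesssim\sum_{k\ge0}2^{-7k/2}\langle h_j\rangle_{p_j,2^kI}$. Enlarging three intervals $2^{k_j}I$ to the largest of them costs at most $2^{2\max k_j}$ in the product of averages. Hence
\[
\prod_j\mathsf m_j(I)^{1/p_j}\lesssim\inf_I\M_{\vec p}(h_1,h_2,h_3),
\]
and sparseness gives \eqref{model}.

\subsection{Size and energy}
By translation and dilation invariance, from now on $\Omega$ has top $[0,1)$. Set
\[
d(x)=\inf_{(x',t')\in\Omega}\big(t'+|x-x'|\big),\qquad\Omega_-=\{(x,t):t\le\min\{d(x),2\}\}.
\]
The function $d$ is $1$-Lipschitz and bounded away from zero. Also $d(x)\ge\operatorname{dist}(x,[0,1])$, and $d(x)\le t\le1$ on $\Omega$. For each $x$ there is $(x',t')\in\Omega$ with $|x-x'|\le2d(x)$ and $t'=\min\{1,2d(x)\}$. Comparing the averaging kernels gives
\begin{equation}\label{below}
[h](x,t)\lesssim(d(x)/t)^8\sup_\Omega[h],\qquad(x,t)\in\Omega_- .
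\end{equation}
Consequently
\begin{equation}\label{Ebound}
\mathsf I(h):=\int_{\Omega_-}(t/d(x))^{10}\,[h](z)\d z\lesssim\sup_\Omega[h].
\end{equation}
Define the \emph{size} and \emph{energy} of $f$ by
\[
\sigma(f)=\sup_\Omega\big[\|f\|_\infty\big],\qquad E(f)=\mathsf I\big(\|f\|_2^2\big),
\]
and put $\delta=\min_j(1/2-1/r_j)>0$. The next lemma is proved in Section \ref{S3}.

\begin{lemma}\label{SE}
Let $\sigma_j,N_j>0$ satisfy $\sigma(f_j)\le\sigma_j$ and $E(f_j)\le\sigma_j^2N_j$. With $L=\max N_j/\min N_j$,
\[
\int_\Omega\mathsf a\d z\lesssim L^{-\delta/4}\prod_{j=1}^3\sigma_jN_j^{1/r_j}.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{local}}
Normalize the three suprema to be $1$, and drop the index $j$ for a moment. Let $F_0=\{\|f\|_r\le1\}$ and $F_n=\{2^{n-1}<\|f\|_r\le2^n\}$ for $n\ge1$. Then $\sup_\Omega[\mathbf 1_{F_n}]\lesssim2^{-np}$. Decompose $f$ into the step functions
\[
f^{n,i}=\mathbf 1_{F_n}\,f\,\mathbf 1_{(2^{i-1},2^i]}(|f|),\qquad n\ge0,\ i\in\mathbb Z .
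\]
We have $\sigma(f^{n,i})\le\sigma_{n,i}:=C2^{i-np}$. Put $N_{n,i}=E(f^{n,i})/\sigma_{n,i}^2$. By \eqref{Ebound},
\[
\sum_i\sigma_{n,i}^rN_{n,i}\lesssim2^{-np(r-2)}\,\mathsf I\big(\mathbf 1_{F_n}\|f\|_r^r\big)\lesssim2^{nr-np(r-1)}.
\]
For $l\in\mathbb Z$ let $b^n_l=2^{l/r}\sum\sigma_{n,i}$, the sum being over those $i$ with $2^{l-1}<N_{n,i}\le2^l$. This sum is at most twice its largest term. Therefore
\begin{equation}\label{bn}
\|b^n\|_{\ell^r}\lesssim2^{-n(p/r'-1)}.
\end{equation}

Now decompose all three functions, and apply Lemma \ref{SE} to each triple of nonzero pieces. For fixed $n_1,n_2,n_3$ the total is at most a constant times
\[
\sum_{l_1,l_2,l_3}2^{-\frac\delta4(\max l_j-\min l_j)}\prod_{j=1}^3b^{n_j}_{j,l_j}\lesssim\prod_{j=1}^3\|b_j^{n_j}\|_{\ell^{r_j}}.
\]
The last step is H\"older's inequality with $l_2-l_1$ and $l_3-l_1$ fixed. Since $p_j>r_j'$, \eqref{bn} lets us sum over the $n_j$. \qed

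\section{Proof of Lemma \ref{SE}}\label{S3}

We first prove three lemmas about the pair $(f_1,f_2)$. They apply equally to $(f_2,f_3)$ and $(f_3,f_1)$. Fix an integer $k\ge2/\delta$ and let $\theta=32k+16$. We use the operator monotone function
\[
u(s)=\frac s{1+s}.
\]

\subsection{Weights and kernels}
Let $\g$ be the standard Gaussian density, and let $\mu$ be the multiple of $\omega^\theta$ with integral $1$. Define an even probability density $w$ by
\[
\widehat w(\xi)=\exp\Big(-\frac{\xi^2}2+\int_0^1\big(\widehat\mu(s\xi)-1\big)\frac{\mathrm ds}s\Big).
\]
Differentiating the Fourier transforms gives
\begin{equation}\label{heat}
t\partial_t\g_t=t^2\g_t'',\qquad t\partial_tw_t=t^2w_t''+\mu_t*w_t-w_t .
\end{equation}
We also have
\begin{equation}\label{wbounds}
w\sim\omega^\theta,\qquad|w^{(i)}|\lesssim_iw .
\end{equation}
To see this, let $\ell$ be the restriction to $|y|>1$ of the L\'evy density $\int_0^1\mu_s\d s/s$, so that $\ell\sim\omega^\theta$ there. Then
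\[
w=\e^{-\int\ell}\;\g*\varpi*\sum_{i\ge0}\frac{\ell^{*i}}{i!},
\]
where the probability measure $\varpi$ comes from the part $|y|\le1$. It has an entire Fourier transform, hence finite moments. The functions that are $O(\omega^\theta)$ form a Banach algebra under convolution, which gives the upper bounds. The term $i=1$ gives the lower bound.

We work in $B(L^2(\R))\bar\otimes\N$, with trace $\Tr$ and norms $\|\cdot\|_2$, $\|\cdot\|_\infty$. Scalar functions act by multiplication, and $\y$ denotes multiplication by the variable. At a point $z$, let $C_j$ be convolution with $f_j^z$, and put
\[
A=w_{|\gamma_1|}^{1/2}\,C_1\,\g^{1/2},\qquad B=\g^{1/2}\,C_2\,w_{|\gamma_2|}^{1/2},\qquad P=A^*A,\qquad Q=BB^* .
\]
Thanks to the Gaussian factor, $\y B$ is bounded and has finite $2$-norm. Using $\omega(y)\omega(y')\le\omega(y-y')$ and Young's inequality for the first bound, and integrating the squared kernel for the second, we get
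\begin{equation}\label{AB}
\|A\|_\infty\lesssim\big[\|f_1\|_\infty\big](z),\qquad\|A\|_2^2\lesssim\big[\|f_1\|_2^2\big](z).
\end{equation}
The same bounds hold for $B$ and $f_2$.

\subsection{The heat flow}

\begin{lemma}\label{flow}
For $n\in\{1,2k\}$,
\[
\int_\Omega\big\|u(P+Q)^{n/2}\,\y B(1+B^*B)^{-1/2}\big\|_2^2\d z\lesssim E(f_1)+\min\{1,\sigma(f_2)\}^{2n}E(f_2).
\]
The same holds with $(A^*,f_1)$ and $(B,f_2)$ exchanged.
\end{lemma}

\begin{proof}
The two assertions have the same proof, and we treat the first.

\emph{Step 1: the functional.} Let $\Phi(s)=\int_0^su^n$. For $S\ge0$ and $\rho=(1+S)^{-1}$, the Hessian of $\Tr\Phi$ at $S$, on self-adjoint directions, is
\[
\mathcal H_S(X,X')=\sum_{i+j=n-1}\Tr\big(u(S)^i\rho\,X\,u(S)^j\rho\,X'\big).
\]
Write $\mathcal H_S(X)=\mathcal H_S(X,X)$. Each summand of $\mathcal H_S(X)$ lies between $0$ and $\Tr(\rho X\rho X)$. In particular $\Tr\Phi$ is convex.

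Let $\widetilde C_j$ be convolution with $f_j(\cdot/\gamma_j)$. For real $x_1,x_2,s$ and $t>0$ put
\[
a_1=w_{|\gamma_1|t}(\cdot-\gamma_1x_1),\qquad a_2=w_{|\gamma_2|t}(\cdot+\gamma_2x_2),\qquad b=\g_t(\cdot-s).
\]
Consider the row of operators
\[
R=\big(b^{1/2}\widetilde C_1^*a_1^{1/2},\ \ b^{1/2}\widetilde C_2a_2^{1/2}\big),
\]
and set
\[
S=RR^*,\qquad G=R^*R,\qquad\mathcal E=\Tr\Phi(S)=\Tr\Phi(G).
\]
When $x_1=x_2=x$ and $s=0$, translations and dilations identify $R$ unitarily with $(A^*,B)$. They identify $S$ with $P+Q$, and $X:=t\partial_sG$ with $R^*\y R$. We keep the names $P,Q$ for the two summands of $S$ at all parameter values. Put $P'=t\partial_{x_1}P$ and $Q'=t\partial_{x_2}Q$.

The kernels of $R$ take values in a fixed finite-dimensional subspace of $\N$. By \eqref{heat} and \eqref{wbounds}, they depend smoothly on the parameters in $L^2(\R^2)$. Hence $S$ and $G$ are smooth in both trace norm and operator norm. As $\Phi$ is holomorphic near $[0,\infty)$ and $\Phi(0)=0$, the differentiations below are justified.

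\emph{Step 2: a differential inequality.} The operator $G$ is linear in $b$, and $S$ is linear in $(a_1,a_2)$. We use $G$ to differentiate in $b$, and $S$ to differentiate in $a_1,a_2$. At $x_1=x_2=x$, $s=0$, \eqref{heat} gives
\begin{align*}
t\partial_t\mathcal E={}&t^2(\partial_s^2+\partial_{x_1}^2+\partial_{x_2}^2)\mathcal E-\mathcal H_G(X)-\mathcal H_S(P')-\mathcal H_S(Q')\\
&+\Tr\big(\Phi'(S)(\mu_t*S-S)\big),
\end{align*}
where the convolution is in $x$. By convexity the last term is at most $\mu_t*\mathcal E-\mathcal E$.

Translating all three weights together leaves $\mathcal E$ unchanged. Therefore $\partial_s\mathcal E=(c_1\partial_{x_1}+c_2\partial_{x_2})\mathcal E$, with $c_1=-1/\gamma_1$ and $c_2=1/\gamma_2$. Put
\[
V=t\big((1+c_1^2)\partial_{x_1}+(1+c_2^2)\partial_{x_2}\big)\mathcal E,\qquad c=2+(c_1-c_2)^2.
\]
Since $\partial_x=\partial_{x_1}+\partial_{x_2}$ and $t^2\partial_{x_1}\partial_{x_2}\mathcal E=\mathcal H_S(P',Q')$, we find
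\[
t^2(\partial_s^2+\partial_{x_1}^2+\partial_{x_2}^2)\mathcal E=t\partial_xV-c\,\mathcal H_S(P',Q').
\]
With the notation $\mathcal L\mathcal E=-t\partial_t\mathcal E+\mu_t*\mathcal E-\mathcal E$, we have shown that
\begin{equation}\label{diff}
\mathcal H_G(X)+\mathcal H_S(P')+\mathcal H_S(Q')+c\,\mathcal H_S(P',Q')\le\mathcal L\mathcal E+t\partial_xV .
\end{equation}
By \eqref{wbounds}, $\pm P',\pm Q'\le CS$. Hence $|V|\lesssim\Tr(Su(S)^n)\lesssim\mathcal E$.

Let $\rho_0=(1+P)^{-1}$, so that $\rho\le\rho_0$. The Cauchy--Schwarz inequality gives
\[
c\,|\mathcal H_S(P',Q')|\le\mathcal H_S(Q')+\frac{c^2n}4\Tr(\rho_0P'\rho_0P').
\]
Let $\mathcal E_0,V_0$ be the quantities corresponding to $f_2=0$ and $n=1$. In that case \eqref{diff} shows that $\Tr(\rho_0P'\rho_0P')\le\mathcal L\mathcal E_0+t\partial_xV_0$. So $\mathcal E_*=\mathcal E+\frac{c^2n}4\mathcal E_0$ and $V_*=V+\frac{c^2n}4V_0$ satisfy
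\begin{equation}\label{diff2}
\mathcal H_G(X)\le\mathcal L\mathcal E_*+t\partial_xV_*,\qquad|V_*|\lesssim\mathcal E_* .
\end{equation}

\emph{Step 3: localization.} Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. The function $\chi(x,t)=\vartheta(t/d(x))\vartheta(1/t)$ is Lipschitz, has compact support in the upper half-plane, and equals $1$ on $\Omega$. Multiply \eqref{diff2} by $\chi$ and integrate by parts:
\[
\int_\Omega\mathcal H_G(X)\d z\lesssim\int\mathcal E_*\Big((t\partial_t\chi)_++|t\partial_x\chi|+(\mu_t*\chi-\chi)_+\Big)\d z .
\]
The first two terms in parentheses are bounded, and are supported where $d(x)/2\le t\le\min\{d(x),2\}$. The third vanishes for $t\ge2$. It also vanishes for $t\ge d(x)$, because $\chi(\cdot,t)$ then attains its maximum at $x$. If $t\le d(x)/4$, then $\chi(x',t)\ne0$ forces $|x-x'|\ge d(x)/2$. Thus the parenthesis is $\lesssim(t/d(x))^{\theta-1}\mathbf 1_{\Omega_-}$.

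By convexity and the bound $\Phi(s)\le s\min\{1,s\}^n$,
\[
\mathcal E_*\lesssim\Tr P+\min\{1,\|Q\|_\infty\}^n\Tr Q .
\]
On $\Omega_-$, \eqref{AB} and \eqref{below} turn this into
\[
\mathcal E_*\lesssim\big[\|f_1\|_2^2\big]+(d(x)/t)^{16n}\min\{1,\sigma(f_2)\}^{2n}\big[\|f_2\|_2^2\big].
\]
Since $\theta-1-16n\ge10$, the integral $\int_\Omega\mathcal H_G(X)\d z$ obeys the bound in the lemma.

\emph{Step 4: a lower bound for the Hessian.} Keep only the summand $(i,j)=(n-1,0)$, and use $Ru(G)^{n-1}(1+G)^{-1}R^*=u(S)^n$. This gives
\[
\mathcal H_G(X)\ge\big\|u(S)^{n/2}\,\y R\,(1+G)^{-1/2}\big\|_2^2 .
\]
The lower right block of $G$ is $B^*B$, so $(1+G)^{-1}\ge0\oplus(1+B^*B)^{-1}$ by the Schur complement formula. The lemma follows.
\end{proof}

\subsection{Pairs of unequal energy}
The next estimate costs only a small power of the larger energy. This is what allows one of the $r_j$ to be large.

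\begin{lemma}\label{unequal}
Suppose that $\|A\|_\infty,\|B\|_\infty\le1$ on $\Omega$, and that $\sigma(f_j)\le1$ and $E(f_j)\le N_j$ for $j=1,2$. Then
\[
\int_\Omega\|A\y B\|_2^2\d z\lesssim\min\{N_1,N_2\}^{1-1/k}\max\{N_1,N_2\}^{1/k}.
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $L_0:=N_2/N_1\ge1$. Apply Lemma \ref{flow} to $\sqrt\lambda f_1$ and $\sqrt\kappa f_2$, where $\lambda\ge1\ge\kappa>0$. This gives
\begin{equation}\label{lk}
\int_\Omega\big\|u(\lambda P+\kappa Q)^{n/2}\y B\big\|_2^2\d z\lesssim\frac{\lambda N_1}\kappa+\kappa^nN_2,\qquad n\in\{1,2k\}.
\end{equation}
We remove $Q$ from the argument of $u$ by extrapolating to $\kappa=0$. For complex $|s|\le\frac12$ and $\rho=(1+\lambda P)^{-1}$,
\[
u(\lambda P+sQ)=(1+s\rho Q)^{-1}\big(u(\lambda P)+s\rho Q\big).
\]
This operator is holomorphic in $s$ and has norm at most $3$. Hence $F(s)=u(\lambda P+sQ)^k\y B$ is holomorphic, and
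\[
\|F(s)\|_2\lesssim\|u(\lambda P)\y B\|_2+\|Q\y B\|_2\lesssim\big\|u(\lambda P+Q)^{1/2}\y B\big\|_2 .
\]
Here we used $Q^2\le2u(Q)$ and the monotonicity of $u$. For $\kappa\le1/(4k)$, apply Cauchy's estimates to the $k$th finite difference of $F$ at $0$ with step $\kappa$. We obtain
\[
\|F(0)\|_2\lesssim\sum_{j=1}^k\|F(j\kappa)\|_2+\kappa^k\big\|u(\lambda P+Q)^{1/2}\y B\big\|_2 .
\]
Square, integrate, and use both cases of \eqref{lk}. The choice $\kappa=L_0^{-1/(2k)}/(4k)$ yields
\[
\int_\Omega\|u(\lambda P)^k\y B\|_2^2\d z\lesssim\frac{\lambda N_1}\kappa+\kappa^{2k}N_2\lesssim\lambda N_1L_0^{1/(2k)}.
\]
For $0\le s\le1$ we have the scalar inequality
\[
s\lesssim L_0^{-1}u(L_0s)+\sum_{1\le2^j\le L_0}2^{-j}u(2^js)^{2k}.
\]
Apply it to $P$, and note that $\|A\y B\|_2=\|P^{1/2}\y B\|_2$. Monotonicity of $u$ and \eqref{lk} with $n=\kappa=1$ show that the first term contributes $O(N_1)$. Therefore
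\[
\int_\Omega\|A\y B\|_2^2\d z\lesssim N_1L_0^{1/(2k)}(1+\log L_0)\lesssim N_1L_0^{1/k}.\qedhere
\]
\end{proof}

\subsection{Localization in frequency}
Fix a weight $W\sim\omega^\theta$ whose Fourier transform has compact support. One may take $\omega^\theta$ convolved with a nonzero, nonnegative band-limited Schwartz function. Fix also a real even function $\nu$ such that $\widehat\nu\in C_c^\infty(\R\setminus\{0\})$ equals $1$ on $\supp\varphi_i-\supp\varphi_j$ for all $i\ne j$. Put
\[
H=\nu/W,\qquad K_j=K_j(z,\zeta)=W^{1/2}\varphi_j(D-\zeta)C_jW^{1/2}.
\]
The function $H$ is bounded. Since $|\check\varphi_j|\lesssim\omega^\theta$, the proof of \eqref{AB} gives $\|K_j\|_\infty\lesssim\sigma(f_j)$ on $\Omega$. Moreover
\begin{equation}\label{trace}
\mathsf a(z)=\int_\R|\Tr(HK_1HK_2HK_3)|\d\zeta .
\end{equation}
Indeed, the trace equals
\[
\int_{\R^3}\nu(y_0)\nu(y_1)\nu(y_2)\,\tau\big(f_1^{z,\zeta}(y_0-y_1)f_2^{z,\zeta}(y_1-y_2)f_3^{z,\zeta}(y_2-y_0)\big)\d y .
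\]
After Fourier inversion in the three functions, each $y_i$ integral evaluates $\widehat\nu$ at a point where it equals $1$.

For two operators $K,K'$ write
\[
\mathcal R(K,K')=\Tr\big(u(K^*K)\,H\,u(K'K'^*)\,H\big).
\]

\begin{lemma}\label{compare}
At every $z$,
\begin{align}
\int_\R\mathcal R(K_1,K_2)\d\zeta&\lesssim\big\|u(P)^{1/2}\y B(1+B^*B)^{-1/2}\big\|_2^2,\label{c1}\\
\int_\R\|K_1HK_2\|_2^2\d\zeta&\lesssim\|A\y B\|_2^2 .\label{c2}
\end{align}
\end{lemma}

\begin{proof}
For operators $Y,Z$, a weight $b$ and a function $v$, set
\[
\mathcal D_{b,v}(Y,Z)=\big\|(1+YbY^*)^{-1/2}\,YvZ\,(1+Z^*bZ)^{-1/2}\big\|_2 .
\]
This is a seminorm in $v$. For $c\ge1$ it has two further properties.
\begin{enumerate}
\item[(i)] If $b'\le cb$, then $\mathcal D_{b,v}(Y,Z)\le c\,\mathcal D_{b',v}(Y,Z)$.
\item[(ii)] If $\|U\|_\infty,\|U'\|_\infty\le c$, then $\mathcal D_{b,v}(UY,ZU')\le c^2\mathcal D_{b,v}(Y,Z)$.
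\end{enumerate}
Property (i) holds because inversion reverses the operator order. For (ii), note that $U(1+T)U^*\le c^2(1+UTU^*)$ for $T\ge0$, whence $U^*(1+UTU^*)^{-1}U\le c^2(1+T)^{-1}$.

Let
\begin{gather*}
Y=w_{|\gamma_1|}^{1/2}C_1,\qquad Z=C_2w_{|\gamma_2|}^{1/2},\\
Y_\zeta=W^{1/2}\varphi_1(D-\zeta)C_1,\qquad Z_\zeta=C_2\varphi_2(D-\zeta)W^{1/2}.
\end{gather*}
Then $\mathcal R(K_1,K_2)=\mathcal D_{W,\nu}(Y_\zeta,Z_\zeta)^2$, and the right side of \eqref{c1} is $\mathcal D_{\g,\g'}(Y,Z)^2$.

Let $\zeta$ run through a finite subset of $\zeta_0+\Delta\mathbb Z$, where $\Delta$ is a large constant. Form the column $\mathbf Y=(Y_\zeta)$ and the row $\mathbf Z=(Z_\zeta)$. The operators $C_j$ commute with Fourier multipliers and $W$ is band-limited, so $\mathbf YW\mathbf Y^*$ and $\mathbf Z^*W\mathbf Z$ are block diagonal. Keeping only the diagonal blocks of $\mathbf Y\nu\mathbf Z$ gives
\[
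\sum_\zeta\mathcal D_{W,\nu}(Y_\zeta,Z_\zeta)^2\le\mathcal D_{W,\nu}(\mathbf Y,\mathbf Z)^2 .
\]
Periodization, Parseval's identity and the Cauchy--Schwarz inequality give, for scalar $h$,
\[
\sum_\zeta|\varphi_j(D-\zeta)h|^2\lesssim\big(\omega^{-2}|\check\varphi_j|^2\big)*|h|^2\lesssim\omega^\theta*|h|^2 .
\]
Since $W*\omega^\theta\lesssim w_{|\gamma_j|}$, the column $U=(W^{1/2}\varphi_1(D-\zeta)w_{|\gamma_1|}^{-1/2})_\zeta$ has norm $O(1)$. We have $\mathbf Y=UY$, and likewise $\mathbf Z=ZU'$ with $\|U'\|_\infty\lesssim1$. Apply (ii), exhaust the lattice, and integrate over $\zeta_0\in[0,\Delta]$. The result is
\[
\int_\R\mathcal R(K_1,K_2)\d\zeta\lesssim\mathcal D_{W,\nu}(Y,Z)^2 .
\]

Because $\widehat\nu\in C_c^\infty(\R\setminus\{0\})$, we can write $\nu=\psi*\g'$ with $\psi$ Schwartz. We have $\g(\cdot-s)\lesssim\omega(s)^{-\theta}W$. Translating $w_{|\gamma_j|}$ by $s$ also changes it by a factor $O(\omega(s)^{-\theta})$. Use (i), then translation invariance of $C_1,C_2$, then (ii):
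\begin{align*}
\mathcal D_{W,\nu}(Y,Z)&\lesssim\int|\psi(s)|\,\omega(s)^{-\theta}\,\mathcal D_{\g(\cdot-s),\g'(\cdot-s)}(Y,Z)\d s\\
&\lesssim\mathcal D_{\g,\g'}(Y,Z)\int|\psi(s)|\,\omega(s)^{-2\theta}\d s .
\end{align*}
This proves \eqref{c1}. For \eqref{c2}, replace $f_j$ by $\epsilon f_j$ in \eqref{c1}, divide by $\epsilon^4$, and apply Fatou's lemma as $\epsilon\to0$.
\end{proof}

\subsection{Decomposition by singular values}
We can now prove Lemma \ref{SE}. By homogeneity, take each $\sigma_j$ to be a small constant, so that all operators $A,B,K_j$ are contractions on $\Omega$ and $E(f_j)\le N_j$. We may assume that the $N_j$ are powers of $4$. Indices are taken modulo $3$, and $\iint$ denotes integration over $(z,\zeta)\in\Omega\times\R$.

Combine \eqref{c1} with $u(P)\le u(P+Q)$ and the case $n=1$ of Lemma \ref{flow}, applied to multiples of the $f_j$. For any $\alpha,\alpha'>0$ this gives
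\begin{equation}\label{R}
\iint\mathcal R\Big(\frac{K_j}\alpha,\frac{K_{j+1}}{\alpha'}\Big)\lesssim\frac{N_j}{\alpha^2}+\frac{N_{j+1}}{\alpha'^2}.
\end{equation}
Similarly, \eqref{c2} and Lemma \ref{unequal} give
\begin{equation}\label{P}
\iint\|K_jHK_{j+1}\|_2^2\lesssim L^{1/k}\min\{N_j,N_{j+1}\}.
\end{equation}

Let $N\ge\min N_j$ run through the powers of $4$. Put
\[
\alpha_j=\alpha_j(N)=\min\{1,\sqrt{N_j/N}\},\qquad K_j^N=K_j\mathbf 1_{[0,\alpha_j(N)]}(|K_j|),
\]
and let $\Theta_N=\Tr(HK_1^NHK_2^NHK_3^N)$. For the first $N$ this is the trace in \eqref{trace}, and $\Theta_N\to0$ as $N\to\infty$.

The difference $\Theta_N-\Theta_{4N}$ is a sum of three terms. In each of them one factor is $K_j^N-K_j^{4N}$, and the other two are $K_i^\circ\in\{K_i^N,K_i^{4N}\}$ with $i=j\pm1$. Such a term vanishes unless $N\ge N_j$. In that case the difference has norm at most $\alpha_j$, and its left and right supports lie under
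\[
\Pi=\mathbf 1_{(\alpha_j/2,\infty)}(|K_j^*|),\qquad\Pi'=\mathbf 1_{(\alpha_j/2,\infty)}(|K_j|).
\]
The modulus of the term is therefore at most
\begin{equation}\label{term}
\|H\|_\infty\,\alpha_j\,\|K_{j-1}^\circ H\Pi\|_2\,\|\Pi'HK_{j+1}^\circ\|_2 .
\end{equation}

Let $i=j+1$. We claim that
\begin{equation}\label{claim}
\iint\|\Pi'HK_i^\circ\|_2^2\lesssim L^{1/k}\alpha_i^2N .
\end{equation}
Suppose first that $N\ge N_i$. We have $\Pi'\le5u(K_j^*K_j/\alpha_j^2)$ and $K_i^\circ K_i^{\circ*}\le2\alpha_i^2u(K_iK_i^*/\alpha_i^2)$. The integrand is thus at most $10\alpha_i^2\mathcal R(K_j/\alpha_j,K_i/\alpha_i)$. Now \eqref{R} applies, with $N_j/\alpha_j^2=N_i/\alpha_i^2=N$. If instead $N<N_i$, then $\alpha_i=1$. Since $\Pi'\le4\alpha_j^{-2}K_j^*K_j$, the integrand is at most $4\alpha_j^{-2}\|K_jHK_i\|_2^2$, and \eqref{P} applies. This proves \eqref{claim}.

The factor $K_{j-1}^\circ H\Pi$ is estimated in the same way. Applying the Cauchy--Schwarz inequality to \eqref{term} and summing over $N$, we obtain
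\[
\int_\Omega\mathsf a\d z\lesssim L^{1/k}\sum_NN\alpha_1(N)\alpha_2(N)\alpha_3(N).
\]
Order the numbers $N_j$ as $N_a\le N_b\le N_c$. On the three ranges starting at $N_a$, $N_b$ and $N_c$, the summand equals $\sqrt{N_aN}$, $\sqrt{N_aN_b}$ and $\sqrt{N_aN_bN_c/N}$ respectively. So the sum is $\lesssim(1+\log L)\sqrt{N_aN_b}$. Finally,
\[
\frac{\sqrt{N_aN_b}}{\prod_jN_j^{1/r_j}}=\Big(\frac{N_a}{N_c}\Big)^{\frac12-\frac1{r_a}}\Big(\frac{N_b}{N_c}\Big)^{\frac12-\frac1{r_b}}\le L^{-\delta}.
\]
As $1/k\le\delta/2$, this proves Lemma \ref{SE}, and with it Theorem \ref{main}. \qed

\section{Weighted norm inequalities}\label{S4}

Let $1\le p_j<q_j<\infty$ for $j=1,2$, let $1\le p_3<\infty$, and suppose that $1/q:=1/q_1+1/q_2>1/p_3'$. Consider scalar weights $v_1,v_2$ with
\begin{equation}\label{weights}
\sup_I\ \langle v_1v_2\rangle_{s,I}\prod_{j=1}^2\langle v_j^{-1}\rangle_{s_j,I}<\infty,\qquad\frac1s=\frac1q-\frac1{p_3'},\quad\frac1{s_j}=\frac1{p_j}-\frac1{q_j}.
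\end{equation}
We use the following consequence of the weighted theory of sparse forms and of multilinear extrapolation \cite{LMO,Nie}. Suppose that nonnegative functions $h_0,h_1,h_2$ satisfy $\int h_0h\le\int\M_{\vec p}(h_1,h_2,h)$ for all bounded, compactly supported $h\ge0$. Then \eqref{weights} implies
\[
\|v_1v_2h_0\|_{L^q}\lesssim\|v_1h_1\|_{L^{q_1}}\|v_2h_2\|_{L^{q_2}} .
\]

\begin{corollary}\label{weighted}
Let $\vec r,\vec p,m$ be as in Theorem \ref{main}, and let $q_1,q_2,q,v_1,v_2$ be as above. Then, for $f_1,f_2\in L^3\otimes\N$,
\[
\|v_1v_2T_m(f_1,f_2)\|_{L^q(\R;L^{r_3'}(\N))}\lesssim\prod_{j=1}^2\|v_jf_j\|_{L^{q_j}(\R;L^{r_j}(\N))}.
\]
In particular the unweighted estimate holds whenever $r_j'<q_j<\infty$ for $j=1,2$ and $1/q=1/q_1+1/q_2>1/r_3$.
\end{corollary}

\begin{proof}
The function $T_m(f_1,f_2)$ takes values in a finite-dimensional space. By compactness of its unit sphere there is a measurable, finitely valued $f:\R\to\N$ with $\|f\|_{r_3}\le1$ and
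\[
\operatorname{Re}\tau(T_m(f_1,f_2)f)\ge\tfrac12\|T_m(f_1,f_2)\|_{r_3'}.
\]
Apply Theorem \ref{main} with $f_3=hf$, and then the result just quoted. For the last assertion, take $p_j$ close to $r_j'$.
\end{proof}

For instance, the bilinear Hilbert transform maps $L^{q_1}(S^3)\times L^{q_2}(S^3)$ to $L^q(S^{3/2})$ when $3/2<q_1,q_2<\infty$ and $q<3$. This allows every $q\in(3/4,3)$. The condition $q<r_3$ can be written
\[
\frac1q>\Big(\frac12-\frac1{r_1}\Big)+\Big(\frac12-\frac1{r_2}\Big),
\]
so it approaches the necessary condition of Theorem \ref{sharp} as $\min\{r_1,r_2\}\to2$.

\subsection{An example: bilinear triangular truncation}
Macaev's theorem states that triangular truncation is bounded on $S^r$ for $1<r<\infty$. Transference from Fourier to Schur multipliers, as in \cite{CKV}, turns Corollary \ref{weighted} into a bilinear analogue.

\begin{corollary}
Let $\vec r$ be as in Theorem \ref{main}. For all real numbers $a_k,b_l,c_n$ and all square matrices $A,B$ of the same size,
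\[
\Big\|\Big(\sum_{l:\ a_k+b_l+c_n>0}A_{kl}B_{ln}\Big)_{k,n}\Big\|_{r_3'}\le C(\vec r)\,\|A\|_{r_1}\|B\|_{r_2}.
\]
\end{corollary}

\begin{proof}
Decreasing the $a_k$ slightly, we may assume that no sum $a_k+b_l+c_n$ vanishes. Take $\gamma=(1,1,-2)$ and $m=\mathbf 1_{\xi_1>\xi_2}$, and let
\[
f_1=\phi\,\big(A_{kl}\,\e^{i(a_k+b_l/2)x}\big)_{k,l},\qquad f_2=\phi\,\big(B_{ln}\,\e^{-i(b_l/2+c_n)x}\big)_{l,n},
\]
where $\phi\ne0$ is a Schwartz function with spectrum in a sufficiently small neighborhood of $0$. Up to multiplication by diagonal unitaries, $f_1$ and $f_2$ equal $\phi A$ and $\phi B$, while $T_m(f_1,f_2)$ equals $\phi^2$ times the matrix in the statement. Apply Corollary \ref{weighted} with $q_1=q_2=3$.
\end{proof}

\end{document}
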